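\documentclass[12pt,a4paper]{amsart}
\usepackage[vmargin=80pt,hmargin=72pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\quand}{\quad\textrm{and}\quad}

\title[Minimal tubes and the Michael--Simon inequality]{Minimal tubes of elliptic integrands and the failure of the Michael--Simon inequality}
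\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that ellipticity of an anisotropic area functional does not imply the Michael--Simon inequality. In every dimension $m\geq2$ and codimension $n\geq5$, an explicit integrand is constructed which has a stable, properly embedded minimal submanifold with volume growth of order $m-1$. The integrand is the square root of a positive definite quadratic form on $m$--vectors, and a minimal submanifold with the same growth exists for all nearby integrands. Lower density bounds and compactness of stationary integral varifolds fail for all of them. The construction may be phrased in terms of the description of field equations as a Lagrangian submanifold: the momenta are found first, and the integrand is obtained afterwards as a generating function.
\end{abstract}

\maketitle
\tableofcontents

% ------------------------------------------------------------------------------
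\section{Introduction}
A basic fact in the theory of minimal submanifolds is that they satisfy the isoperimetric and Sobolev inequalities of Euclidean space, with constants which depend only on the dimensions. This is due to Allard \cite{All72} and to Michael and Simon \cite{MS73}. It implies that an $m$--dimensional minimal submanifold has volume at least $c\,r^m$ in a ball of radius $r$ centered at one of its points, and this bound underlies the compactness and regularity theory of stationary varifolds (see, for instance, \cite{Sim83}). The original proofs rest on the monotonicity formula.

For anisotropic energies, in which the area element is weighted by a function $\Psi$ of the tangent plane, much less is available. The natural hypothesis on $\Psi$ is ellipticity, under which Almgren proved the partial regularity of minimizers \cite{Alm68}. However, the monotonicity formula is special to the area \cite{All74}, and Allard had to assume a lower density bound in his regularity theorem for stationary hypersurfaces \cite{All86}. The validity of an anisotropic Michael--Simon inequality, which would supply such a bound, is among the open problems listed by De Lellis, De Philippis, Kirchheim and Tione in \cite[Section 8]{DDKT21}.

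Very recently, the inequality has been established for large classes of integrands. De Philippis and Pigati \cite{DP26}, building on unpublished work of Almgren, proved it for surfaces in $\RR^3$ and integrands close to the area. Firester and Tsiamis \cite{FT26} proved it under a condition which makes sense in any codimension and holds for all convex even integrands in codimension one. De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR26} (see the account in \cite{JKL26}) obtained it in every dimension and codimension under the rank condition (AC1), which is one half of the atomic condition of \cite{DDG18}. The inequality is in turn a hypothesis of the regularity theorem of De Rosa, Firester and Tsiamis \cite{DFT26}.

This leaves the following question: does the Michael--Simon inequality hold for every elliptic integrand? Jakimiuk, Kolasi\'nski and Le\'sniak \cite{JKL26} have shown that the atomic condition may fail for strictly polyconvex integrands. But a failure of (AC1) only provides diffuse stationary varifolds, to which the inequality does not apply. To our knowledge, the question has remained open.

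In this paper, we answer it in the negative. The basic example is the flat cylinder
\[ \bigl\{ \bigl(\theta_1-\theta_2,\ e^{\ii\theta_1},\ e^{\ii\theta_2},\ e^{-\ii(\theta_1+\theta_2)}\bigr) \,:\, \theta_1,\theta_2\in\RR \bigr\} \subset \RR\times\CC^3=\RR^7 \,. \]
It stays at a fixed distance from a line, and we prove that it is minimal and stable for an explicit Euclidean norm on bivectors. Long pieces of it have large area and short boundary. We obtain a counterexample of this kind in every dimension $m\geq2$ and codimension $n\geq5$, for an open set of elliptic integrands (Theorems \ref{th:tube} and \ref{th:main}). For these integrands there is no lower density bound, and smooth embedded minimal submanifolds of bounded volume may converge to a varifold carried by an $(m-1)$--plane. In higher codimension they may even converge to a line, and no further collapse is possible (Theorem \ref{th:line}). Codimensions two, three and four are not decided here.

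Our construction may be phrased in terms of the description of field equations given by Campos, Guzm\'an and Marrero \cite{CGM12}, which extends that of Tulczyjew for Mechanics \cite{Tul76}. There, the equations define a Lagrangian submanifold of a premultisymplectic manifold, and the Lagrangian is only a generating object for it. We will first look for momenta along the cylinder, which is a linear problem, and then for a generating function. The latter is far from unique, and we use the remaining freedom to achieve stability. Fitting an integrand to a prescribed solution is a familiar strategy in regularity theory (see \cite{GT26,MS03,SY00,Sze04}), and the second variation was made positive by enlarging the Hessian of the integrand in \cite{KT03}. The mechanism of the example is the resonance $e^{\ii\theta_1}e^{\ii\theta_2}e^{\ii\theta_3}=1$, which ties the radius of the cylinder to its period.

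The paper is organized in the following way. Section \ref{sec:integrands} contains the definitions and the consequences of the existence of a minimal tube. In Section \ref{sec:multi}, we write the minimal surface equation in multisymplectic terms and give a criterion for the existence of an elliptic generating function. The counterexample is constructed in Section \ref{sec:tubes}, and Section \ref{sec:conclusions} collects our conclusions and some remaining questions. An appendix deals with tubes of arbitrary dimension around a line.

% ------------------------------------------------------------------------------
\section{Elliptic integrands} \label{sec:integrands}
In this section, we fix the terminology and reduce the problem to the construction of a periodic minimal submanifold. We always assume that $m\geq2$. For the theory of varifolds, we refer to \cite{All72,Sim83}.

\subsection{Integrands and minimal submanifolds}

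\begin{definition}
An \emph{integrand} of degree $m$ on $\RR^{m+n}$ is a smooth positive function $\Psi$ on the set of non-zero simple $m$--vectors such that $\Psi(c\Lambda)=|c|\Psi(\Lambda)$ for $c\neq0$. It is \emph{elliptic} if it extends to a norm on $\ext^m\RR^{m+n}$, smooth away from the origin, such that $\Psi-c\,|\cdot|$ is convex for some $c>0$.
\end{definition}

An integrand is the same thing as a positive smooth function on the Grassmannian of unoriented $m$--planes, and the $C^k$ topologies are understood in this sense. The above condition is open in the $C^2$ topology, and it implies ellipticity in the sense of Almgren \cite[5.1.2]{Fed69}.

\begin{example}[\textbf{Hilbertian integrands}]
Let $G$ be a scalar product on $\ext^m\RR^{m+n}$ and $\Psi(\Lambda)=G(\Lambda,\Lambda)^{1/2}$. The Hessian of $\Psi$ at $\Lambda\neq0$ is non-negative and its kernel is $\RR\Lambda$. By homogeneity and compactness of the sphere, $\Psi$ is elliptic. We call such an integrand \emph{Hilbertian}. The area corresponds to the standard scalar product. \hfill$\lhd$
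\end{example}

For an immersion $U$ of an open subset of $\RR^m$, we write
\[ \Lambda_U=\partial_1U\wedge\dots\wedge\partial_mU \,. \]
The energy $\int\Psi(\Lambda_U)\,d^mx$ is independent of the parametrization, so it is defined for any $m$--dimensional submanifold $M$. We say that $M$ is \emph{$\Psi$--minimal} if the first variation of the energy vanishes for all compactly supported deformations, and that it is \emph{stable} if, in addition, the second variation is non-negative. For a minimal submanifold, the second variation depends only on the normal component of the velocity of the deformation.

\subsection{The Michael--Simon inequality}
Let $V$ be an $m$--varifold with weight $\|V\|$. Its first variation with respect to $\Psi$ is
\[ \delta_\Psi V(X)=\int\langle B_\Psi(\Lambda),DX(y)\rangle\,dV(y,\Lambda) \,, \]
where $X$ is a compactly supported vector field, $\Lambda$ is a unit simple $m$--vector and $\langle B_\Psi(\Lambda),A\rangle$ is the derivative at $\eps=0$ of $\Psi((\mathrm{id}+\eps A)_*\Lambda)$. The varifold is \emph{stationary} if $\delta_\Psi V=0$. Condition (AC1) requires that every average of the matrices $B_\Psi(\Lambda)$ have rank at least $m$.

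\begin{definition}
An integrand $\Psi$ satisfies the \emph{Michael--Simon inequality} if there is a constant $C$ such that
\begin{equation} \label{eq:MS}
\|V\|(\RR^{m+n})^{\frac{m-1}{m}}\leq C\,\|\delta_\Psi V\|(\RR^{m+n})
\end{equation}
for every integral $m$--varifold $V$ with compact support.
\end{definition}

For a compact piece $M$ of a smooth minimal submanifold, $\delta_\Psi M$ is a boundary integral with bounded density. Thus, \eqref{eq:MS} contains the isoperimetric inequality
\begin{equation} \label{eq:iso}
\HH^m(M)^{\frac{m-1}{m}}\leq C\,\HH^{m-1}(\partial M) \,.
\end{equation}
The functional form of the inequality, for a minimal submanifold without boundary, reads
\begin{equation} \label{eq:sobolev}
\Bigl(\int_M|f|^{\frac{m}{m-1}}\,d\HH^m\Bigr)^{\frac{m-1}{m}}\leq C\int_M|\nabla f|\,d\HH^m \,,\quad \forall f\in C^1_c(M) \,.
\end{equation}

\begin{definition}
Let $1\leq k<m$. A \emph{$k$--tube} is a non-empty, smooth, properly embedded $m$--dimensional submanifold without boundary which is invariant under the translations of a lattice of a $k$--dimensional subspace, called the \emph{axis}, and whose quotient by that lattice is compact.
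\end{definition}

\begin{proposition} \label{th:consequences}
If an integrand $\Psi$ admits a minimal $k$--tube $M$, then:
\begin{enumerate}
\item The inequalities \eqref{eq:MS}, \eqref{eq:iso} and \eqref{eq:sobolev} fail, whatever the constant $C$.
\item There are properly embedded $\Psi$--minimal submanifolds through the origin with arbitrarily small volume in the unit ball.
\item There is a sequence of properly embedded $\Psi$--minimal submanifolds, with locally uniformly bounded volume, which converges to a stationary varifold whose weight is a positive multiple of the measure $\HH^k$ on the axis. In particular, the limit is not rectifiable.
\item There is a stationary integral $m$--varifold whose support is the whole of $\RR^{m+n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By periodicity, $M$ lies at bounded distance from its axis, any ball of radius $R\geq1$ contains at most $CR^k$ of its volume, and $\HH^m(M\cap B_R)\geq cR^k$ for large $R$.

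By the coarea formula and Sard's theorem, there is $r\in[R,2R]$ such that $M\cap\bar B_r$ is a compact manifold whose boundary has measure at most $CR^{k-1}$. Since
\[ k\,\frac{m-1}{m}-(k-1)=1-\frac km>0 \,, \]
inequality \eqref{eq:iso}, and hence \eqref{eq:MS}, fails as $R\to\infty$. A cut-off function at scale $R$ contradicts \eqref{eq:sobolev} in the same way. This proves (1).

Translations and dilations preserve minimality, and
\begin{equation} \label{eq:small}
\HH^m\bigl((\eps M+y)\cap B_R\bigr)\leq C\eps^{m-k}R^k \,,\quad \forall y\in\RR^{m+n},\ 0<\eps\leq R \,.
\end{equation}
This gives (2).

The orthogonal complement of the axis has dimension $m+n-k>m-k$. Therefore, we may place $\lfloor\eps^{k-m}\rfloor$ pairwise disjoint translates of $\eps M$ within distance $C\eps^{n/(m+n-k)}$ of the axis. Over each cell of the dilated lattice, their union has volume $(v+o(1))\eps^k$, where $v$ is the volume of the quotient of $M$. So the weights converge to a positive multiple of $\HH^k$ on the axis. A subsequence converges in the sense of varifolds, and stationarity passes to the limit. This proves (3).

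Finally, take a sequence $(y_j)$ in which every point of a countable dense set occurs infinitely often, and $\eps_j>0$ with $\sum\eps_j^{m-k}<\infty$. By \eqref{eq:small}, the sum of the varifolds $\eps_jM+y_j$ has locally finite weight. It is integral and stationary, and its support contains a dense set, which proves (4).
\end{proof}

% ------------------------------------------------------------------------------
\section{Multisymplectic formulation of the minimal surface equation} \label{sec:multi}
In this section, we regard $\Psi$--minimal immersions as the solutions of a first order field theory on the trivial bundle $\pi\colon\RR^m\times\RR^{m+n}\to\RR^m$. Repeated indices $i$ and $\alpha$ are summed.

\subsection{The Lagrangian submanifold of an integrand}
Let $\MM\pi$ be the extended multimomentum bundle of $\pi$, with coordinates $(x^i,u^\alpha,p,p^i_\alpha)$. The first jet bundle of $\MM\pi\to\RR^m$ has additional coordinates $(u^\alpha_j,p_j,p^i_{\alpha j})$ and carries the premultisymplectic form
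\[ \widetilde\Omega=-dp^i_{\alpha i}\wedge du^\alpha\wedge d^mx-dp^i_\alpha\wedge du^\alpha_i\wedge d^mx \,. \]
According to \cite[Section 4.1]{CGM12}, a Lagrangian function $L$ generates the $(m+1)$--Lagrangian submanifold
\[ S_L=\Bigl\{ p^i_\alpha=\frac{\partial L}{\partial u^\alpha_i}\,,\ \ p^i_{\alpha i}=\frac{\partial L}{\partial u^\alpha} \Bigr\} \,. \]
A field solves the Euler--Lagrange equations if and only if it lifts to a section of $\MM\pi$ whose first prolongation takes values in $S_L$.

We take $L=\Psi(\Lambda)$, where $\Lambda=u_1\wedge\dots\wedge u_m\neq0$ and $u_i=(u^\alpha_i)$. The submanifold, which we denote by $S_\Psi$, is then given by
\begin{equation} \label{eq:SPsi}
p^i_\alpha=d\Psi_\Lambda(u_1\wedge\dots\wedge u_{i-1}\wedge e_\alpha\wedge u_{i+1}\wedge\dots\wedge u_m) \quand p^i_{\alpha i}=0 \,.
\end{equation}
The second group of equations is linear and does not involve $\Psi$. The first one involves $\Psi$ only through its differential at the tangent planes of the solution. We will solve them in this order.

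\subsection{Generating functions}
Let $U\colon\RR^m\to\RR^{m+n}$ be an immersion and $\omega\colon\RR^m\to(\ext^m\RR^{m+n})^*$ be a smooth map. Replacing $d\Psi_\Lambda$ by $\omega$ in the first group of equations \eqref{eq:SPsi}, we obtain momenta $p^i_\alpha$ along $U$ and therefore, putting $p=0$, a section of $\MM\pi$. For a vector field $X$ along $U$, let
\[ \dot\Lambda=\frac{d}{d\eps}\Big|_{\eps=0}\Lambda_{U+\eps X} \,,\quad\textrm{so that}\quad \omega(\dot\Lambda)=p^i_\alpha\,\partial_iX^\alpha \,. \]

\begin{definition}
The field $\omega$ is \emph{balanced} if $\partial_ip^i_\alpha=0$ for all $\alpha$ or, equivalently, if $\int\omega(\dot\Lambda)\,d^mx=0$ for every $X$ with compact support.
\end{definition}

\begin{proposition} \label{th:generating}
Let $K\subset\ext^m\RR^{m+n}$ be a subspace which contains all the values of $\Lambda_U$, and let $\Gamma\colon K\to(\ext^m\RR^{m+n})^*$ be a linear map. Suppose that:
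\begin{enumerate}
\item $g(\Lambda,\Lambda')=(\Gamma\Lambda)(\Lambda')$ is a scalar product on $K$, and $g(\Lambda_U,\Lambda_U)$ is constant;
\item the field $\omega=\Gamma\Lambda_U$ is balanced.
\end{enumerate}
Then the annihilator $K'$ of $\Gamma(K)$ is a complement of $K$. Moreover, for any scalar product $g'$ on $K'$, the immersion $U$ is minimal for the Hilbertian integrand defined by $G=g\oplus g'$.
\end{proposition}

\begin{proof}
As $g$ is positive definite, $\Gamma$ is injective and $K\cap K'=\{0\}$. Counting dimensions, we see that $K'$ is a complement of $K$. For $\Lambda\in K$, the covectors $G(\Lambda,\cdot)$ and $\Gamma\Lambda$ agree on $K$ and vanish on $K'$, so they are equal. Hence $d\Psi_{\Lambda_U}=\omega/c$, where $c$ is the constant $\Psi(\Lambda_U)$. Since $\omega/c$ is balanced, the prolongation of the corresponding section of $\MM\pi$ satisfies both groups of equations \eqref{eq:SPsi}.
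\end{proof}

Note that the submanifolds $S_\Psi$ obtained from different choices of $g'$ coincide over the jets whose $m$--vector belongs to $K$. Note also that the components of $\Gamma\Lambda$ transverse to $K$ play no role in condition (1). They act as Lagrange multipliers, and we may choose them in order to fulfil (2).

% ------------------------------------------------------------------------------
\section{Minimal tubes} \label{sec:tubes}
This section contains our main results. We begin with the momenta and the integrand in dimension two. Next, we study the second variation and the effect of perturbing the integrand. At the end, we pass to arbitrary dimension.

\subsection{The momenta and the integrand}
Let $n\geq5$ and write $\RR^{n+2}=\RR\times\CC^3\times\RR^{n-5}$, with coordinates $(t,z_1,z_2,z_3,y)$. On the parameter plane, we consider the linear functions
\[ \theta_0=x^1-x^2 \,,\quad \theta_1=x^1 \,,\quad \theta_2=x^2 \,,\quad \theta_3=-x^1-x^2 \,, \]
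and their differentials $\xi_0,\dots,\xi_3$. We identify $2$--forms with functions by means of $dx^1\wedge dx^2$. From now on, $(j,k,l)$ denotes a cyclic permutation of $(1,2,3)$. Then
\begin{equation} \label{eq:xi}
\xi_1+\xi_2+\xi_3=0 \,,\quad \xi_k\wedge\xi_l=1 \,,\quad \xi_0\wedge\xi_j=q_j \,,\quad (q_1,q_2,q_3)=(1,1,-2) \,.
\end{equation}
We define
\[ U=(\theta_0,\ e^{\ii\theta_1},\ e^{\ii\theta_2},\ e^{\ii\theta_3},\ 0) \,. \]
Let $e_0$ be the unit vector of the $t$--axis. The map $U$ induces an embedding of the torus $\TT=\RR^2/2\pi\ZZ^2$ in $\RR^{n+2}/2\pi\ZZ e_0$. Its image $\Sigma\subset\RR^{n+2}$ is therefore a $1$--tube, parametrized by the cylinder $\RR^2/2\pi\ZZ(1,1)$. Along $U$, we write $z_j=e^{\ii\theta_j}$, so that $z_1z_2z_3=1$.

Now, we introduce the constant $2$--forms
\begin{equation} \label{eq:forms}
a_j=\frac{dt\wedge dz_j}{\ii q_j} \,,\quad b_j=-d\bar z_k\wedge d\bar z_l \,,\quad c_j=dz_k\wedge d\bar z_l \,,\quad \kappa_j=\frac{\ii}{2}\,dz_j\wedge d\bar z_j \,.
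\end{equation}
The $\kappa_j$, together with the real and imaginary parts of the $a_j$, $b_j$ and $c_j$, are a basis of the $21$--dimensional space of $2$--forms on $\RR\times\CC^3$. For a bivector $\Lambda$, let $\Lambda''$ be its component orthogonal to $\ext^2(\RR\times\CC^3)$, and put
\[ \Pi\Lambda=\bigl((a_j-b_j)(\Lambda),\ \kappa_j(\Lambda),\ \Lambda''\bigr)_{j=1,2,3} \quand K=\ker\Pi \,. \]
From $dz_j=\ii z_j\xi_j$ and \eqref{eq:xi}, we obtain that
\begin{equation} \label{eq:gauss}
a_j(\Lambda_U)=z_j \,,\quad b_j(\Lambda_U)=\bar z_k\bar z_l=z_j \,,\quad c_j(\Lambda_U)=z_k\bar z_l \,,\quad \kappa_j(\Lambda_U)=0 \,.
\end{equation}
Thus, $\Lambda_U$ takes values in $K$.

A vector field along $U$ may be written as
\[ X=\bigl(\tau,\ z_j(\rho_j+\ii\phi_j),\ X''\bigr) \,, \]
with real functions $\tau$, $\rho_j$, $\phi_j$. The differential of its $j$-th complex component is $\ii z_jW_j$, where
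\begin{equation} \label{eq:TN}
W_j=T_j+\ii N_j \,,\quad T_j=\rho_j\xi_j+d\phi_j \,,\quad N_j=\phi_j\xi_j-d\rho_j \,.
\end{equation}
So, passing from $U$ to $U+\eps X$ amounts to replacing $\xi_0$ by $\xi_0+\eps\,d\tau$ and $\xi_j$ by $\xi_j+\eps W_j$ in the expressions of $dt$ and $dz_j$. It follows that
\begin{equation} \label{eq:linear}
\begin{aligned}
\bar z_j\,a_j(\dot\Lambda)&=q_j^{-1}(d\tau\wedge\xi_j+\xi_0\wedge W_j) \,, &
\bar z_j\,b_j(\dot\Lambda)&=\bar W_k\wedge\xi_l+\xi_k\wedge\bar W_l \,, \\
\bar z_kz_l\,c_j(\dot\Lambda)&=W_k\wedge\xi_l+\xi_k\wedge\bar W_l \,, &
\kappa_j(\dot\Lambda)&=\xi_j\wedge N_j \,.
\end{aligned}
\end{equation}

\begin{proposition} \label{th:minimal}
For every $\lambda>0$, the tube $\Sigma$ is minimal for the Hilbertian integrand $\Psi_\lambda$ given by
\begin{equation} \label{eq:Psi}
\Psi_\lambda(\Lambda)^2=\sum_{j=1}^3\Bigl(|4a_j(\Lambda)-3b_j(\Lambda)|^2+|c_j(\Lambda)|^2\Bigr)+\lambda\,|\Pi\Lambda|^2 \,.
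\end{equation}
\end{proposition}

\begin{proof}
Given real numbers $r_a,r_b,r_c$, we consider the map
\[ \Gamma\Lambda=\re\sum_j\Bigl(\overline{a_j(\Lambda)}\,(r_aa_j+r_bb_j)+r_c\,\overline{c_j(\Lambda)}\,c_j\Bigr) \,,\quad \Lambda\in K \,. \]
The associated bilinear form on $K$ is symmetric and
\[ g(\Lambda,\Lambda)=(r_a+r_b)\sum_j|a_j(\Lambda)|^2+r_c\sum_j|c_j(\Lambda)|^2 \,. \]
It is positive definite if $r_a+r_b>0$ and $r_c>0$, and $g(\Lambda_U,\Lambda_U)$ is constant by \eqref{eq:gauss}.

The real parts of the first three expressions in \eqref{eq:linear} are, up to exact forms, $\rho_j$, $\rho_k+\rho_l$ and $\rho_k+\rho_l$. Therefore, for $X$ with compact support,
\[ \int(\Gamma\Lambda_U)(\dot\Lambda)\,d^2x=(r_a+2r_b+2r_c)\int(\rho_1+\rho_2+\rho_3)\,d^2x \,. \]
Hence, both conditions of Proposition \ref{th:generating} hold for $(r_a,r_b,r_c)=(4,-3,1)$.

For this choice, $K'$ is defined by $4a_j-3b_j=c_j=0$. The component in $K$ of a bivector $\Lambda$ has the same coordinates $c_j$ as $\Lambda$, and its coordinates $a_j=b_j$ are equal to $(4a_j-3b_j)(\Lambda)$. Taking $g'=\lambda|\Pi\,\cdot\,|^2$, we arrive at \eqref{eq:Psi}.
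\end{proof}

\subsection{The second variation}
We collect the components of $X$ and $dX$ in
\[ Y=(\tau,\rho_j,\phi_j,X'') \quand Z=(d\tau,T_j,N_j,dX'') \,. \]
The analogous components of $dU$ are $Z_0=(\xi_0,\xi_j,0,0)$. The integrand \eqref{eq:Psi} is invariant under the rotations $z_j\mapsto g_jz_j$ with $|g_j|=1$ and $g_1g_2g_3=1$. Consequently,
\[ \Psi_\lambda(\Lambda_{U+\eps X})=F_\lambda(Z_0+\eps Z) \]
for a function $F_\lambda$ which does not depend on $x$, is smooth near $Z_0$, and is homogeneous of degree two. Let $Q_\lambda$ be the Hessian of $F_\lambda$ at $Z_0$. The second variation is then $\int Q_\lambda(Z)\,d^2x$. Since $\Psi_\lambda(\Lambda_U)=\sqrt6$ and $\Pi\Lambda_U=0$, we have that
\begin{equation} \label{eq:Q}
Q_\lambda(Z_0)=2\sqrt6 \quand Q_\lambda(Z)=Q_1(Z)+\frac{\lambda-1}{\sqrt6}\,|\Pi\dot\Lambda|^2 \,.
\end{equation}
By \eqref{eq:linear}, $|\Pi\dot\Lambda|^2$ is comparable to $|PZ|^2$, where $P$ is the constant linear map whose components are $dX''$ and
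\begin{equation} \label{eq:P}
\begin{aligned}
\mathsf K_j&=\xi_j\wedge N_j \,,\\
\mathsf I_j&=q_j^{-1}\,\xi_0\wedge N_j+N_k\wedge\xi_l+\xi_k\wedge N_l \,,\\
\mathsf R_j&=q_j^{-1}(d\tau\wedge\xi_j+\xi_0\wedge T_j)-T_k\wedge\xi_l-\xi_k\wedge T_l \,.
\end{aligned}
\end{equation}

As the coefficients are constant, we may use the Fourier transform. The frequencies of the cylinder are the covectors
\begin{equation} \label{eq:freq}
\zeta=\zeta_1\xi_1+\zeta_2\xi_2 \,,\quad \zeta_1+\zeta_2\in\ZZ \,.
\end{equation}
We complexify the real components $Y$ and $Z$, and extend $Q_\lambda$ to a Hermitian form. For $Y\in\CC^{n+2}$, let $Z(\zeta,Y)$ be obtained by replacing $d$ with $\ii\zeta$ in the definition of $Z$, and put
\[ h_\lambda(\zeta,Y)=Q_\lambda(Z(\zeta,Y)) \,. \]

The tangent field $dU(v)$ has components $Y_v=(\xi_0(v),0,\xi_j(v),0)$. Reparametrizations of $U$ are minimal, so every tangent field solves the linearized Euler--Lagrange equations. The symbol of these equations is the matrix of $h_\lambda(\zeta,\cdot)$, whence
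\begin{equation} \label{eq:gauge}
h_\lambda(\zeta,Y+Y_v)=h_\lambda(\zeta,Y) \,,\quad \forall v\in\CC^2 \,.
\end{equation}
We say that $Y$ is \emph{normal} if it is orthogonal to all the $Y_v$.

The next lemma expresses the rigidity of $\Sigma$: an infinitesimal deformation which preserves the constraint $K$ changes $dU$, up to reparametrization, only by a dilation.

\begin{lemma} \label{th:rigidity}
For each $R>0$ there is a constant $C$ with the following property. If $\zeta$ is as in \eqref{eq:freq}, $|\zeta|\leq R$ and $Y\in\CC^{n+2}$, then there exist $v\in\CC^2$ and $\mu\in\CC$ such that $Z=Z(\zeta,Y+Y_v)$ satisfies
\[ |Z-\mu Z_0|\leq C\,|PZ| \,. \]
\end{lemma}

\begin{proof}
Adding $Y_v$ to $Y$ adds $\xi_j(v)\xi_j$ to $N_j$. So we may choose $v$ in such a way that $N_1\wedge\xi_2=\xi_1\wedge N_2=0$. We will write $\approx$ for equality up to an error bounded by $C|PZ|$, with $C$ depending only on $R$. In particular, $dX''\approx0$ and all the expressions \eqref{eq:P} are $\approx0$.

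From $\mathsf K_1$ and $\mathsf K_2$, we get $N_1\approx0$ and $N_2\approx0$. Then $\mathsf I_3$ and $\mathsf K_3$ give $\xi_0\wedge N_3\approx0$ and $\xi_3\wedge N_3\approx0$. As $q_3\neq0$, also $N_3\approx0$.

Differentiating \eqref{eq:TN}, we find the identities
\[ \ii\zeta\wedge N_j=T_j\wedge\xi_j \quand \ii\zeta\wedge T_j=\xi_j\wedge N_j \,. \]
They imply that there are numbers $s_j$ with
\begin{equation} \label{eq:s}
T_j\approx s_j\xi_j \quand s_j\,(\zeta\wedge\xi_j)\approx0 \,.
\end{equation}
Put $s=s_1+s_2+s_3$. Substituting in $\mathsf R_j$, we obtain that
\begin{equation} \label{eq:tau}
d\tau\wedge\xi_j\approx q_j(s-2s_j) \,.
\end{equation}
Since $\sum\xi_j=0$ and $\sum q_j=0$, the sum of these three relations is
\begin{equation} \label{eq:qs}
q_1s_1+q_2s_2+q_3s_3\approx0 \,.
\end{equation}

Suppose that $\zeta_1+\zeta_2\neq0$, so that $|\zeta_1+\zeta_2|\geq1$. The three numbers $\zeta\wedge\xi_j$ are $-\zeta_2$, $\zeta_1$ and $\zeta_2-\zeta_1$. Their sum is zero and one of them has modulus at least $1/2$, so two of them have modulus at least $1/4$. By \eqref{eq:s}, two of the $s_j$ are $\approx0$ and, by \eqref{eq:qs}, so is the third. Then \eqref{eq:tau} gives $d\tau\approx0$, and the result holds with $\mu=0$.

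If $\zeta_1+\zeta_2=0$, then $\zeta$ is a multiple of $\xi_0$ and $d\tau=\mu\xi_0$ for some $\mu\in\CC$. Now \eqref{eq:tau} reads $\mu\approx s-2s_j$. Adding up, we get $s\approx3\mu$, and thus $s_j\approx\mu$ for every $j$. Therefore, $Z\approx\mu Z_0$.
\end{proof}

\begin{proposition} \label{th:stable}
If $\lambda$ is large enough, then $\Sigma$ is stable for $\Psi_\lambda$. Moreover, a smooth normal field $X$ on $\TT$ for which $\int_\TT Q_\lambda(Z)\,d^2x=0$ is the normal component of a constant vector.
\end{proposition}

\begin{proof}
We start with high frequencies. Let $X\neq0$ be a normal vector at a point and $\zeta\neq0$ be a covector. Along the line $dU+\eps X\otimes\zeta$, the tangent bivector is an affine function of $\eps$ whose derivative is not proportional to $\Lambda_U$. By ellipticity, $Q_1$ is positive on the components of $X\otimes\zeta$. Now, $Z(\zeta,Y)$ is $\ii$ times the components of such a (complexified) rank-one map, plus a term of size $O(|Y|)$. So there are $R,c>0$ such that, using \eqref{eq:Q},
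\begin{equation} \label{eq:high}
h_\lambda(\zeta,Y)\geq h_1(\zeta,Y)\geq c\,|\zeta|^2|Y|^2 \quad\textrm{for $Y$ normal, $|\zeta|\geq R$ and $\lambda\geq1$.}
\end{equation}

Next, let $\zeta$ be as in \eqref{eq:freq} with $|\zeta|\leq R$. Take $v$ and $\mu$ as in Lemma \ref{th:rigidity}, and write $Z(\zeta,Y+Y_v)=\mu Z_0+Z'$. By \eqref{eq:Q}, \eqref{eq:gauge} and the lemma, there are positive constants $C_1,c_1$, independent of $\lambda$, $\zeta$ and $Y$, such that
\[ h_\lambda(\zeta,Y)\geq2\sqrt6\,|\mu|^2-C_1|\mu||Z'|-C_1|Z'|^2+c_1(\lambda-1)|Z'|^2 \,. \]
Hence, for large $\lambda$,
\begin{equation} \label{eq:low}
h_\lambda(\zeta,Y)\geq|\mu|^2+|Z'|^2 \,.
\end{equation}
Thus $h_\lambda\geq0$ at all the frequencies of the cylinder, and stability follows from Plancherel's theorem.

The frequencies of $\TT$ are among those in \eqref{eq:freq}. If $X$ is as in the statement, then $h_\lambda$ vanishes on every Fourier coefficient of $Y$. By \eqref{eq:high}, the coefficients with $|\zeta|\geq R$ are zero. By \eqref{eq:low}, each of the remaining ones satisfies $Z(\zeta,Y+Y_v)=0$ for some $v$. Summing these finitely many modes and taking real parts, we obtain a tangent field whose sum with $X$ has zero differential, that is, it is constant.
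\end{proof}

From here on, we fix $\lambda$ as in Proposition \ref{th:stable}.

\subsection{Perturbation of the integrand}
The symmetry of $\Psi_\lambda$ made the computations explicit, but the existence of a tube does not depend on it. We show this by a standard application of the implicit function theorem (compare with \cite{Whi87}).

\begin{proposition} \label{th:open}
Every integrand $\Phi$ of degree two on $\RR^{n+2}$ which is close enough to $\Psi_\lambda$ in the $C^4$ topology admits a minimal $1$--tube, parametrized by $U+X$ for a smooth normal field $X$ on $\TT$.
\end{proposition}

\begin{proof}
For a small normal field $X$ on $\TT$, let $\EE=\EE(\Phi,X)\colon\TT\to\RR^{n+2}$ be the Euler--Lagrange expression $(\partial_ip^i_\alpha)$ of $\Phi$ at $U+X$. It has two properties. First, $\int_\TT\EE\,d^2x=0$, because the momenta are periodic. Second, $\EE$ is orthogonal to the tangent planes of $U+X$, because the energy is invariant under reparametrizations. Denoting by $\perp$ and $\top$ the components normal and tangent to $U$, the second property gives
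\begin{equation} \label{eq:tangent}
|\EE^\top|\leq C\,\|X\|_{C^1}\,|\EE^\perp| \,.
\end{equation}

Let $\mathcal T=\{e^\perp:e\in\RR^{n+2}\}$. The map $e\mapsto e^\perp$ is injective. Indeed, if a constant vector is everywhere of the form $dU(v)$, then its $j$-th complex component belongs to $\ii z_j\RR$ for all values of $z_j$, so it vanishes, and this forces $v=0$.

The derivative $J$ of $X\mapsto\EE(\Psi_\lambda,X)^\perp$ at $X=0$ is the Jacobi operator. It is formally self-adjoint, and it is strongly elliptic by \eqref{eq:high}. Its kernel contains $\mathcal T$ by translation invariance, and it equals $\mathcal T$ by Proposition \ref{th:stable}. Consider the map
\[ (\Phi,X,e)\longmapsto\EE(\Phi,X)^\perp-e^\perp \,, \]
where $X$ is a normal field of class $C^{2,1/2}$ which is $L^2$--orthogonal to $\mathcal T$, and the values are normal fields of class $C^{0,1/2}$. This map and its derivative with respect to $(X,e)$ are continuous near $(\Psi_\lambda,0,0)$, for the $C^4$ topology on $\Phi$. At that point, the derivative is $(X,e)\mapsto JX-e^\perp$, which is an isomorphism by the Fredholm alternative and the Schauder estimates.

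So, for $\Phi$ near $\Psi_\lambda$, there is a small solution $(X,e)$ of $\EE^\perp=e^\perp$. Using the first property of $\EE$ and \eqref{eq:tangent}, we deduce that
\[ 0=\int_\TT\EE\cdot e\,d^2x\geq\int_\TT|e^\perp|^2\,d^2x-C\,\|X\|_{C^1}|e|^2 \,. \]
As $X$ is small, $e=0$ and therefore $\EE=0$. By elliptic regularity, $X$ is smooth. Finally, $U+X$ still induces an embedding of $\TT$ in $\RR^{n+2}/2\pi\ZZ e_0$, so its image is a $1$--tube.
\end{proof}

\subsection{Failure of the Michael--Simon inequality}
We now let $m\geq2$ be arbitrary. Write $\RR^{m+n}=\RR^{n+2}\times\RR^{m-2}$, and let $\mathbf e$ be a unit $(m-2)$--vector of the second factor. Every $m$--vector decomposes uniquely as $\Lambda=\Lambda'\wedge\mathbf e+\Lambda^*$, where $\Lambda'\in\ext^2\RR^{n+2}$ and $\Lambda^*$ is orthogonal to $\ext^2\RR^{n+2}\wedge\mathbf e$. We define the Hilbertian integrand $\Psi$ by
\begin{equation} \label{eq:Psim}
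\Psi(\Lambda)^2=\Psi_\lambda(\Lambda')^2+|\Lambda^*|^2 \,.
\end{equation}

\begin{theorem} \label{th:tube}
Let $m\geq2$ and $n\geq5$. We have that:
\begin{enumerate}
\item The $(m-1)$--tube $\Sigma\times\RR^{m-2}\subset\RR^{m+n}$ is minimal and stable for the integrand \eqref{eq:Psim}.
\item Every integrand in a $C^4$ neighborhood of \eqref{eq:Psim} is elliptic and admits a minimal $(m-1)$--tube diffeomorphic to $S^1\times\RR^{m-1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Given an integrand $\widetilde\Psi$ of degree $m$, put $\Phi(\Lambda')=\widetilde\Psi(\Lambda'\wedge\mathbf e)$. We claim that, if $U'$ is a $\Phi$--minimal immersion of $\RR^2$ in $\RR^{n+2}$, then $(x,w)\mapsto(U'(x),w)$, with $w\in\RR^{m-2}$, is $\widetilde\Psi$--minimal. In fact, its momenta \eqref{eq:SPsi} do not depend on $w$, so the equations reduce to $\partial_1p^1_\alpha+\partial_2p^2_\alpha=0$. If $e_\alpha\in\RR^{n+2}$, then $p^1_\alpha$ and $p^2_\alpha$ are the momenta of $U'$ for $\Phi$. If $e_\alpha\in\RR^{m-2}$, they vanish because $e_\alpha\wedge\mathbf e=0$. This proves the claim.

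The minimality in (1) now follows from Proposition \ref{th:minimal}. Assertion (2) follows from Proposition \ref{th:open}, since $\Phi$ depends continuously on $\widetilde\Psi$ and ellipticity is an open condition.

A normal field $X(x,w)$ along $\Sigma\times\RR^{m-2}$ takes values in $\RR^{n+2}$. The component $\Lambda'$ of the tangent $m$--vector of $(U+\eps X,w)$ is $\Lambda_{U+\eps X(\cdot,w)}$. By \eqref{eq:Psim}, the energy density is at least $\Psi_\lambda(\Lambda_{U+\eps X(\cdot,w)})$, with equality for $\eps=0$. Therefore, the second variation is at least the integral with respect to $w$ of the second variations of the slices, and these are non-negative by Proposition \ref{th:stable}.
\end{proof}

Combining this with Proposition \ref{th:consequences}, we obtain the answer to the question raised in the Introduction.

\begin{theorem} \label{th:main}
For every $m\geq2$ and $n\geq5$, there is a non-empty $C^4$--open set of elliptic integrands of degree $m$ on $\RR^{m+n}$ which do not satisfy the Michael--Simon inequality. For each of them, conclusions (1)--(4) of Proposition \ref{th:consequences} hold with $k=m-1$. The set contains the Hilbertian integrand \eqref{eq:Psim}, for which the inequality fails even among stable, smooth, embedded minimal submanifolds.
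\end{theorem}

We close the section with a compact version of the example.

\begin{example}[\textbf{Small minimal tori}]
For every positive integer $N$, the surface $N^{-1}\Sigma$ is invariant under translation by $2\pi e_0$. It descends to an embedded, stable, $\Psi_\lambda$--minimal torus in the flat torus $\RR^7/2\pi\ZZ^7$, whose area is a constant multiple of $1/N$. Thus, for an elliptic integrand on a compact manifold, there need not be any positive lower bound for the area of closed stable minimal surfaces. \hfill$\lhd$
\end{example}

% ------------------------------------------------------------------------------
\section{Conclusions and future work} \label{sec:conclusions}
We have constructed periodic minimal submanifolds for an open set of elliptic integrands by prescribing a section of the multimomentum bundle before the generating function. They show that the Michael--Simon inequality, lower density bounds and the compactness of stationary integral varifolds do not follow from ellipticity. In particular, the hypothesis (AC1) in \cite{DGPR26} cannot be replaced by ellipticity, and the theorem of \cite{FT26} for convex integrands in codimension one does not extend to codimension five or higher.

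Our construction uses three complex coordinates, and it gives no information in codimensions two, three and four. The first open case is that of surfaces in $\RR^4$. It would also be interesting to know whether an elliptic integrand which admits no minimal tube may still violate \eqref{eq:MS}, and to compare the absence of tubes with (AC1).

% ------------------------------------------------------------------------------
\appendix
\section{Tubes around a line}
The tubes of Theorem \ref{th:tube} lose only one dimension at large scales. In this appendix, we show that the volume growth may be linear in any dimension, provided that the codimension is large enough, and that the resulting collapse is the strongest possible.

\begin{theorem} \label{th:line}
Let $m\geq2$. We have that:
\begin{enumerate}
\item There is a Hilbertian integrand of degree $m$ on $\RR^{4m-1}$ which admits a minimal $1$--tube. Consequently, it has a stationary varifold which is a limit of smooth embedded minimal submanifolds and whose weight is carried by a line.
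\item For any integrand, the weight of a stationary varifold vanishes on every set of zero $\HH^1$ measure.
\end{enumerate}
\end{theorem}

\begin{proof}
We label the coordinates of $\CC^{2m-1}$ by $j\in\{1,2,\dots,m,2',\dots,m'\}$. On $\RR^m$, we put
\[ \theta_0=x^1-x^2-\dots-x^m \,,\quad \theta_1=x^1 \,,\quad \theta_h=x^h \,,\quad \theta_{h'}=-x^1-x^h \quad (2\leq h\leq m) \,, \]
and $\xi_j=d\theta_j$. The map $U=(\theta_0,(e^{\ii\theta_j})_j)$ induces an embedding of $\RR^m/2\pi\ZZ^m$ in $(\RR/2\pi\ZZ)\times\CC^{2m-1}$, so its image is a $1$--tube. The induced metric has constant coefficients. We keep the notation \eqref{eq:TN} for the variations of $U$, and we write $\equiv$ for equality up to a divergence which is linear in $X$.

Fix $h\in\{2,\dots,m\}$, and let $\Xi_h$ be the wedge product of the $dz_s$ with $s\in\{2,\dots,m\}\setminus\{h\}$. For $j$ in the ordered triple $(1,h,h')$, let $a_{hj}$ and $b_{hj}$ be the forms \eqref{eq:forms}, built with $(z_1,z_h,z_{h'})$ in place of $(z_1,z_2,z_3)$ and multiplied by $\Xi_h$. Modulo the $dx^s$, we have $\xi_0=dx^1-dx^h$. Hence, the computation \eqref{eq:gauss} applies and shows that
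\[ a_{hj}(\Lambda_U)=b_{hj}(\Lambda_U)=:\chi_{hj} \,,\quad |\chi_{hj}|=1 \,. \]
So $\Lambda_U$ takes values in the common kernel $K$ of the forms $a_{hj}-b_{hj}$.

As in \eqref{eq:linear}, each factor $dz_j$ or $d\bar z_j$ of one of these forms contributes $\rho_j$ to the real part of its logarithmic variation, up to a divergence. The contributions of $\Xi_h$ cancel in the difference, and we get
\begin{equation} \label{eq:multipliers}
\re\bigl(\bar\chi_{hj}\,(a_{hj}-b_{hj})(\dot\Lambda)\bigr)\equiv\rho_j-\rho_k-\rho_l \,,
\end{equation}
where $k$ and $l$ are the other two members of the triple. On the other hand, the first variation of the area gives
\begin{equation} \label{eq:area}
\langle\Lambda_U,\dot\Lambda\rangle=|\Lambda_U|^2\Bigl(\langle\xi_0,d\tau\rangle+\sum_j\langle\xi_j,T_j\rangle\Bigr)\equiv|\Lambda_U|^2\sum_j|\xi_j|^2\rho_j \,,
\end{equation}
where covectors are measured with the induced metric.

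The three right-hand sides of \eqref{eq:multipliers} which correspond to a triple are linearly independent, and every index belongs to some triple. Therefore, \eqref{eq:area} can be cancelled by a constant linear combination of the expressions \eqref{eq:multipliers}. That is, there are real numbers $r_{hj}$ such that the map
\[ \Gamma\Lambda=\langle\Lambda,\cdot\,\rangle+\sum_{h,j}r_{hj}\re\bigl(\overline{a_{hj}(\Lambda)}\,(a_{hj}-b_{hj})\bigr) \,,\quad \Lambda\in K \,, \]
makes $\Gamma\Lambda_U$ balanced. The associated bilinear form on $K$ is the standard scalar product, and $|\Lambda_U|$ is constant. Now (1) follows from Propositions \ref{th:generating} and \ref{th:consequences}.

To prove (2), let $V$ be stationary and let $\mathsf B$ be the matrix-valued measure obtained by pushing $B_\Psi(\Lambda)\,dV$ forward to $\RR^{m+n}$. Each row of $\mathsf B$ is a divergence-free vector measure, that is, a $1$--current of locally finite mass and without boundary. Such a current gives no mass to sets of zero $\HH^1$ measure \cite[\S26]{Sim83}. By homogeneity, the trace of $B_\Psi(\Lambda)$ is $m\Psi(\Lambda)$, which is bounded below by a positive constant. Hence $\|V\|\leq C\operatorname{tr}\mathsf B$, and the result follows.
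\end{proof}

% ------------------------------------------------------------------------------
\begin{thebibliography}{99}

\bibitem{All72} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{All74} W.~K. Allard, \emph{A characterization of the area integrand}, Symposia Mathematica XIV, Academic Press, 1974, 429--444.

\bibitem{All86} W.~K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44, Amer. Math. Soc., 1986, 1--28.

\bibitem{Alm68} F.~J. Almgren, \emph{Existence and regularity almost everywhere of solutions to elliptic variational problems among surfaces of varying topological type and singularity structure}, Ann. of Math. 87 (1968), 321--391.

\bibitem{CGM12} C.~M. Campos, E. Guzm\'an and J.~C. Marrero, \emph{Classical field theories of first order and Lagrangian submanifolds of premultisymplectic manifolds}, J. Geom. Mech. 4 (2012), 1--26.

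\bibitem{DDKT21} C. De Lellis, G. De Philippis, B. Kirchheim and R. Tione, \emph{Geometric measure theory and differential inclusions}, Ann. Fac. Sci. Toulouse Math. 30 (2021), 899--960.

\bibitem{DDG18} G. De Philippis, A. De Rosa and F. Ghiraldin, \emph{Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies}, Comm. Pure Appl. Math. 71 (2018), 1123--1148.

\bibitem{DGPR26} G. De Philippis, L. Gennaioli, A. Pigati and F. Rindler, preprint, 2026; Theorems 1.1 and 1.6, as quoted in \cite{JKL26}.

\bibitem{DP26} G. De Philippis and A. Pigati, \emph{Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds}, arXiv:2601.10647.

\bibitem{DFT26} A. De Rosa, B. Firester and R. Tsiamis, \emph{Regularity of varifolds with bounded anisotropic first variation}, arXiv:2609.20459.

\bibitem{Fed69} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

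\bibitem{FT26} B. Firester and R. Tsiamis, \emph{The anisotropic Michael--Simon inequality}, arXiv:2608.31164.

\bibitem{GT26} A. Guerra and R. Tione, \emph{A singular minimizer of a smooth strongly polyconvex functional in two dimensions}, arXiv:2609.32404.

\bibitem{JKL26} J. Jakimiuk, S. Kolasi\'nski and M. Le\'sniak, \emph{Geometry of the atomic condition}, arXiv:2607.22782.

\bibitem{KT03} J. Kristensen and A. Taheri, \emph{Partial regularity of strong local minimizers in the multi-dimensional calculus of variations}, Arch. Ration. Mech. Anal. 170 (2003), 63--89.

\bibitem{MS73} J.~H. Michael and L.~M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\RR^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem{MS03} S. M\"uller and V. \v{S}ver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157 (2003), 715--742.

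\bibitem{Sim83} L. Simon, \emph{Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

\bibitem{SY00} V. \v{S}ver\'ak and X. Yan, \emph{A singular minimizer of a smooth strongly convex functional in three dimensions}, Calc. Var. Partial Differential Equations 10 (2000), 213--221.

\bibitem{Sze04} L. Sz\'ekelyhidi Jr., \emph{The regularity of critical points of polyconvex functionals}, Arch. Ration. Mech. Anal. 172 (2004), 133--152.

\bibitem{Tul76} W.~M. Tulczyjew, \emph{Les sous-vari\'et\'es lagrangiennes et la dynamique lagrangienne}, C. R. Acad. Sci. Paris S\'er. A 283 (1976), 675--678.

\bibitem{Whi87} B. White, \emph{The space of $m$-dimensional surfaces that are stationary for a parametric elliptic functional}, Indiana Univ. Math. J. 36 (1987), 567--602.

\end{thebibliography}
\end{document}
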